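# Finite-time blow-up for the SQG equation with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, compactly supported solution of the inviscid surface quasi-geostrophic (SQG) equation that starts from rest and becomes singular in finite time. The force is compactly supported and smooth in space and time, including at the singular time. At that time the solution is continuous but belongs to no Hölder class. The construction gives blow-up for the whole family $u=\nabla^\perp\Lambda^{-\beta}\theta$, $0<\beta<2$. The range is sharp, since $\beta=2$ is the two-dimensional Euler equation.

## 1. Introduction

Consider, on $\mathbb R^2$,
$$
\partial_t\theta+u\cdot\nabla\theta=f,\qquad u=\nabla^\perp\Lambda^{-\beta}\theta,\qquad \Lambda=(-\Delta)^{1/2}. \tag{1.1}
$$
For $\beta=2$ this is the Euler equation, whose smooth solutions are global. For $\beta=1$ it is the SQG equation, for which the question of singularity formation goes back to Constantin, Majda and Tabak [CMT]. For $0<\beta<2$, smooth solutions exist locally in time and are unique; see [CCCGW] and [CDLM, §1].

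Equation (1.1) with $f=0$ is the transport step in the splitting schemes of Holden, Karlsen and Karper [HKK]. Their analysis has to work around the lack of a global theory for this step. We show that, once smooth sources are allowed, global regularity fails for every $\beta<2$.

**Theorem 1.** *Let $0<\beta<2$. There exist $f\in C_c^\infty((0,\infty)\times\mathbb R^2)$ and a solution $\theta\in C^\infty([0,1)\times\mathbb R^2)$ of (1.1), with $\theta(0)=0$, such that:*

1. *$\theta$ is supported in a fixed ball and extends continuously to $[0,1]\times\mathbb R^2$.*
2. *For every $\alpha$ with $\max\{0,1-\beta\}<\alpha\le1$, the Hölder seminorm $[\theta(t)]_\alpha$ tends to infinity as $t\uparrow1$, and $[\theta(1)]_\alpha=\infty$.*

*In particular, $\|\nabla\theta(t)\|_{L^\infty}\to\infty$ as $t\uparrow 1$.*

The force is used in an essential way. We do not settle the unforced problem or the problem with fractional dissipation.

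### Previous results

For SQG, Córdoba [Co] excluded the simple hyperbolic blow-up scenario. He and Kiselev [HK] constructed solutions that either blow up or grow exponentially. Singularities in the family (1.1) are known for solutions of infinite energy [CC], and for some $\beta>1$ in the presence of a boundary [KRYZ, Zl] or for touching patches [JZ].

The closest result is due to Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [CDLM]. They prove blow-up for $0<\beta<1$ with a force in $L^1_tH^s_x$, for $s$ slightly above the well-posedness threshold $3-\beta$. Their mechanism is linear shearing, and they explain that it is too slow at $\beta=1$.

Blow-up with a smooth force, and in some cases without force, has recently been obtained for the porous medium equation [CM, ABC, Zh] and for the Boussinesq, three-dimensional Euler and Navier–Stokes equations [AB, OAI].

To our knowledge, Theorem 1 is the first blow-up result for smooth finite-energy solutions on the plane for SQG, or for any $\beta\in[1,2)$, with a force in a well-posedness class. For $\beta<1$ it is the first with a smooth force.

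### The mechanism

We use the layer-by-layer strategy of Córdoba and Martínez-Zoroa [CM], in which the force introduces tiny seeds and absorbs errors of very high order. The dynamics is inspired by the cascade of filament instabilities discussed in [HPGS] and computed by Scott and Dritschel [SD]. Each step has two parts.

*A saddle produces a filament* (Sections 4–5). Suppose that the flow is close to a pendulum flow in a region where $\theta$ is constant. A tiny bump placed at the saddle is stretched exponentially fast into a thin filament. In coordinates that follow the filament, its self-interaction is small, even though the shear it generates is very large.

*The filament produces a much faster saddle* (Sections 6–7). We seed an unstable wave on the filament and construct it to high order, in the spirit of Grenier [Gr]. The wave creates Kelvin's cat's-eye pattern, which is again a pendulum flow.

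Three choices allow the step to be repeated.

- The filament has a flat top. The cat's eyes then lie where $\theta$ is constant, so there is no singular critical layer.
- The wave is almost neutral, with growth rate $\lambda\ll1$. We control it up to an amplitude $\delta\gg\lambda^2$. The new saddle has rate $\sqrt\delta\gg\lambda$, so it produces enormous stretching before the wave changes.
- We superpose several growing waves so that the amplitude near the origin is momentarily decreasing. The unstable curve of the saddle then passes above the other saddles, and the next filament stays a graph.

### Notation

Let $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{\psi,\theta\}=\nabla^\perp\psi\cdot\nabla\theta$. Let $\Gamma(p)=c_\beta|p|^{\beta-2}$ be the kernel of $\Lambda^{-\beta}$, and put
$$
\mathcal U\theta=\nabla^\perp\Gamma*\theta,\qquad \mathcal F(\theta)=\partial_t\theta+\mathcal U\theta\cdot\nabla\theta,\qquad \kappa=\tfrac12\min\{1,2-\beta\}.
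$$
For functions supported in a fixed ball, $\|\mathcal UF\|_{C^m}\lesssim\|F\|_{C^{m+1}}$.

Fix a smooth even cutoff $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Fix a smooth $\chi_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set $\Gamma_d(p)=\chi(|p|/d)\Gamma(p)$.

## 2. A shear flow and its neutral mode

For $\xi\ne0$ let $K_\xi=(\xi^2-\partial_y^2)^{-\beta/2}$. Its convolution kernel is
$$
k_\xi(y)=\int\Gamma(x,y)e^{i\xi x}dx=c\int_0^\infty s^{(\beta-3)/2}e^{-s\xi^2-y^2/(4s)}ds,\qquad c>0. \tag{2.1}
$$
For any real $\xi$, let $K^d_\xi$ be the operator obtained by replacing $\Gamma$ with $\Gamma_d$.

Fix an even $\Theta\in C_c^\infty(\mathbb R)$ that is nonincreasing on $[0,\infty)$ and equal to a positive constant near $0$. It generates the shear flow $(U(y),0)$, where
$$U=-\lim_{\xi\to0}K_\xi\Theta'.$$
The Fourier transform shows that this limit exists in every $C^m$, because $\beta<2$. For $y>0$,
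$$
-K_\xi\Theta'(y)=\int_0^\infty\big[k_\xi(y-y')-k_\xi(y+y')\big]\,|\Theta'(y')|\,dy'.
$$
By (2.1), this expression and its derivative at $y=0$ are positive and increase as $\xi\downarrow0$. Thus $U$ is odd, $U>0$ on $(0,\infty)$, and $U'(0)>0$. Since $\|\nabla^2(\Gamma-\Gamma_d)\|_{L^1}\lesssim d^{\beta-2}$, we also have
$$
\|U'+(K_0^d\Theta)''\|_{C^m}\lesssim_m d^{\beta-2}. \tag{2.2}
$$

The function $q=-\Theta'/U$ is smooth, even and nonnegative. The linearization of (1.1) at $\Theta(y)$ acts on the coefficient of $e^{i\xi x}$ as
$$
\partial_t+i\xi(U+\Theta'K_\xi)=\partial_t+i\xi UP_\xi,\qquad P_\xi=1-qK_\xi .
$$
Choose $\mathcal Y=\{y_0\le|y|\le y_1\}$, with $y_0>0$, containing $\operatorname{supp}\Theta'$ in its interior. We regard $P_\xi$ as an operator on smooth functions supported in $\mathcal Y$. Division by $U$ is continuous on this space.

**Lemma 2.1.** *After replacing $\Theta(y)$ by $c\Theta(c'y)$ for suitable $c,c'>0$, we have $U'(0)=1$ and the following.*

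*(a) $P_m$ has a continuous inverse for every integer $|m|\ge2$.*

*(b) There is a smooth, real, even $\phi$ with $\phi(0)=1$ such that $\Theta_1=q\phi$ satisfies $K_1\Theta_1=\phi$. The kernel of $P_1$ is spanned by $\Theta_1$, and $P_1$ has a continuous right inverse on $\{F:\int\phi F=0\}$.*

*(c) There is a real odd $\Theta_2$ with $P_1\Theta_2=\Theta_1/U$. With $K'=\partial_\xi K_\xi|_{\xi=1}$,*
$$
I_1:=\int\phi\,\Theta_2/U>0,\qquad I_2:=-\int\Theta_1K'\Theta_1>0 .
$$

*Proof.* The operator $Q_\xi=q^{1/2}K_\xi q^{1/2}$ on $L^2(\{q>0\})$ is compact and self-adjoint, and its kernel is positive. By the Perron–Frobenius theorem, its norm is a simple eigenvalue with a positive eigenfunction. This eigenfunction is therefore even. The norm is continuous in $\xi>0$ and tends to $0$ as $\xi\to\infty$.

For $F=q^{1/2}|U|$ we have $\|F\|^2=-\int U\Theta'=\lim_{\xi\to0}\langle K_\xi\Theta',\Theta'\rangle$. On the other hand,
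$$
\langle Q_\xi F,F\rangle-\langle K_\xi\Theta',\Theta'\rangle=4\iint_{y>0>y'}k_\xi(y-y')|\Theta'(y)\Theta'(y')|\,dy\,dy'
$$
is positive and increases as $\xi\downarrow0$. Hence $\|Q_\xi\|>1$ for small $\xi$, and $\|Q_\xi\|=1$ for some $\xi>0$. A dilation of $\Theta$ moves this value of $\xi$ to $1$. Multiplying $\Theta$ by a constant does not change $q$, so we can also arrange $U'(0)=1$.

The symbol of $K_\xi$ is strictly decreasing in $|\xi|$, so $\|Q_m\|<1$ for $|m|\ge2$. The compact operator $qK_\xi$ on $L^2(\mathcal Y)$ has the same nonzero eigenvalues as $Q_\xi$, with the same multiplicities. Now (a) and (b) follow from the Fredholm alternative. Smoothness and continuity in $C^\infty$ follow because $K_\xi$ gains $\beta$ derivatives.

On odd functions $1-Q_1$ is positive definite. Put $F_0=q^{1/2}\phi/U$ and $\Theta_2=q^{1/2}(1-Q_1)^{-1}F_0$. Then $P_1\Theta_2=\Theta_1/U$ and $I_1=\langle F_0,(1-Q_1)^{-1}F_0\rangle>0$. Finally, $I_2>0$ because $K'$ has a negative symbol. ∎

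Set $\sigma=I_1/I_2$. By solving a Vandermonde system, fix real numbers $\alpha_j$ such that
$$
Z_*(T):=\sum_{j=1}^{12}\alpha_je^{jT}=(1+T)^{-2}+O(T^{12})\qquad(T\to0). \tag{2.3}
$$

## 3. The iteration

To a large number $G$, which will be the inverse width of a filament, we associate
$$
\varepsilon=G^{-\kappa/4},\quad d=G^{\kappa/12},\quad \lambda=G^{-\kappa^2/24},\quad \mu=\lambda^{\kappa/12},\quad \delta=(\lambda/\mu)^2 .
$$
These parameters satisfy
$$
\varepsilon d^2=d^{-1}\le\lambda^4,\qquad d^{\beta-2}\le\lambda^4,\qquad \max\{\lambda^\kappa,\ \lambda^{\kappa-2}\delta,\ \sqrt\delta\,\}\le\mu^6 . \tag{3.1}
$$
Let $\Pi_G=\{|x|\le1/\mu,\ |y|\le5\}$. Fix a nonnegative space-time mollifier $\varrho(t,p)$, even in $p$ and supported in $\{0<t<1,\ |p|<1\}$. Put $C_\gamma^*=1+\|\partial^\gamma\varrho\|_{L^1}$.

**Definition.** A *$(G,B)$-state* consists of:

- a time $t_0\ge2$ and a rate $\nu\in[G^{-2},G^2]$;
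- a matrix $M$ with $\det M>0$, $|M^{\pm1}|\le G^2$ and $M\Pi_G\subset\{|p|\le1\}$;
- a smooth function $\theta$ on $(-\infty,t_0+\nu^{-1}\mu^{-1/2}]\times\mathbb R^2$, even in $p$, which vanishes for $t\le1$ and for $|p|\ge2-1/G$.

Write $t=t_0+\tau/\nu$ and $p=M(x,y)$, and call $0\le\tau\le\mu^{-1/2}$ the *active interval*. We require:

**(S1)** $|\partial_{t,p}^\gamma\theta|\le C^*_\gamma G^{B(|\gamma|+1)}$ for all $\gamma$.

**(S2)** At each active time, $\theta$ is constant on $M\Pi_G$.

**(S3)** At each active time, the normalized velocity $V=\nu^{-1}M^{-1}\mathcal U\theta$ satisfies
$$
\big\|V-\big(y,\ (1+\mu\tau)^{-2}\sin x\big)\big\|_{C^1_{x,y}(\Pi_G)}\le\mu^5 .
$$

In Section 7 we show that $(G,12)$-states exist for all large $G$. The main work is the following step.

**Proposition 3.1.** *Let $N\ge1$ be an integer and $B_0\ge1$. Let $G_0$ be sufficiently large in terms of $N$ and $B_0$, and put*
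$$
G=\exp\big((\log G_0)^2\big),\qquad A=G^{-(1-\beta)_+-\kappa/N}.
$$
*For every $(G_0,B_0)$-state $\theta$ there is a $(G,2N+10)$-state $\theta'$ such that:*

*(i) $\theta'=\theta$ for $t\le t_0$. The new active interval lies in the interior of the old one and has physical length at most $1/G_0$.*

*(ii) $\|\theta'-\theta\|_{L^\infty}+\|\mathcal F(\theta')-\mathcal F(\theta)\|_{C^N_{t,p}}\le G_0^{-2}$ on the domain of $\theta'$.*

*(iii) At each new active time $t$ there is a point $p$ with $|p|\le G^{-1+1/N}$ and $|\theta'(t,p)-\theta'(t,0)|\ge\frac12\Theta(0)A$.*

**Proof of Theorem 1.** Take $G_1$ large and put $G_{n+1}=\exp((\log G_n)^2)$. Choose a nondecreasing sequence $N_n\to\infty$ that grows so slowly that $G_n$ exceeds the threshold of Proposition 3.1 for $(N,B_0)=(N_n,2N_n+10)$. Starting from a $(G_1,12)$-state, we obtain states $\theta_n$. Their active intervals shrink to a time $t_\infty$, and the left endpoints $t_n$ increase to $t_\infty$.

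By (ii), $\theta_n$ converges uniformly on $[0,t_\infty]\times\mathbb R^2$ to some $\theta$, and $\mathcal F(\theta_n)$ converges there in every $C^N$ to some $f$. By (i), $\theta=\theta_n$ for $t\le t_n$. Hence $\theta$ is smooth and $\mathcal F(\theta)=f$ for $t<t_\infty$. Both functions vanish for $t\le1$ and for $|p|\ge2$. By Borel's lemma, $f$ extends to an element of $C_c^\infty((0,\infty)\times\mathbb R^2)$.

We have $\|\theta-\theta_{n+1}\|_{L^\infty}\le2G_{n+1}^{-2}$, whereas the amplitude $A$ at step $n$ is at least $G_{n+1}^{-3/2}$. So (iii) gives
$$
[\theta(t)]_\alpha\gtrsim G_{n+1}^{\,\alpha(1-1/N_n)-(1-\beta)_+-\kappa/N_n}\qquad(t_{n+1}\le t\le t_\infty).
$$
This tends to infinity if $\alpha>(1-\beta)_+$. Finally, replace $\theta(t)$ by $t_\infty\theta(t_\infty t)$ and $f(t)$ by $t_\infty^2f(t_\infty t)$. ∎

### Conventions for the proof of Proposition 3.1

The parameters $\varepsilon,d,\lambda,\mu,\delta$ belong to the new level $G$. We write $\mu_0$ and $\Pi_0$ for the old $\mu$ and the old box.

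For a function $F$ of specified variables, $F=\mathcal O(s)$ means that
$$|\partial^\gamma F|\le G^{o(1)}s\quad\text{for every multi-index }\gamma .$$
Here $o(1)\to0$ as $G_0\to\infty$, for fixed $\gamma,N,B_0$, uniformly over old states. We call $F$ *tame* if $F=\mathcal O(1)$, and *negligible* if $F=\mathcal O(G^{-k})$ for every $k$.

Fixed powers of $G_0$ and of $\log G$ are $G^{o(1)}$. Thus $\nu^{\pm1}$, $M^{\pm1}$, $\theta$ and $V$ are tame. Every correction procedure below has a finite number of steps, independent of $G$.

## 4. An invariant curve of the old flow

We work in the old variables $(\tau,x,y)$. The field $V$ is odd and divergence free.

The unstable manifold of the origin for $\dot x=y$, $\dot y=\mu_0y+\sin x$ is the graph of an odd function $H$ satisfying
$$
HH'=\mu_0H+\sin x,\qquad \tfrac12H^2=1-\cos x+\mu_0\int_0^xH .
$$
The second identity shows that $H$ is globally defined and that $2|\sin(x/2)|<H\le2+2\mu_0x$ for $x>0$. It also gives $H\ge\frac12\sqrt{\mu_0}$ for $x\ge1$. From $H'=\mu_0+(\sin x)/H$ we get
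$$
|H'|\le1+\mu_0,\qquad H'(0)\ge1,\qquad H'\ge\tfrac12\ \text{on }[-1,1].
$$
Moreover $|H''|\lesssim\mu_0^{-1/2}$, and higher derivatives are bounded by powers of $1/\mu_0$. For $|x|\ge1$ this follows by differentiating the equation. For $|x|\le1$ it follows from the smooth dependence of the unstable manifold on $\mu_0$.

The function $h_0=H(x)/(1+\mu_0\tau)$ satisfies
$$h_{0,\tau}+h_0h_{0,x}=(1+\mu_0\tau)^{-2}\sin x.$$
Its graph is therefore transported by the model field in (S3).

**Lemma 4.1.** *On $0\le\tau\le\mu_0^{-1/2}$, $|x|\le1/\mu_0$, there is a solution $h$, odd in $x$, of*
$$
h_\tau+ah_x=V_2(\tau,x,h),\qquad a:=V_1(\tau,x,h),
$$
*such that $h$ and $a$ are within $\mu_0$ of $h_0$ in $C^1_x$. Each derivative of $h$ and $a$ is bounded by a power of $G_0$. Along every curve with $|\dot x-a|\le\mu_0$,*
$$
\exp\Big(-\int_{\tau_1}^{\tau_2}a_x\,d\tau\Big)\lesssim\mu_0^{-1/2}\qquad(\tau_1\le\tau_2). \tag{4.1}
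$$

*Proof.* Transport the graph of $H$ by $V$, put $k=h-h_0$, and assume as a bootstrap hypothesis that $\|k\|_{C^1_x}\le\mu_0/2$. Then $\|a-h_0\|_{C^1_x}\le\mu_0$. Characteristics are outgoing at $x=\pm1/\mu_0$, so no boundary condition is needed.

Let $\bar H(x)=H(\max\{|x|,1\})\in[\frac12\sqrt{\mu_0},4]$. Along a curve as in the statement,
$$
\frac d{d\tau}\log\bar H(x)\le h_{0,x}+C\sqrt{\mu_0}\quad\text{almost everywhere}.
$$
For $|x|>1$ this follows from $|\dot x-h_0|\le2\mu_0$. For $|x|\le1$ it follows from $h_{0,x}\ge0$. Integration gives (4.1), first with $h_{0,x}$ in place of $a_x$, and then as stated.

Let $E$ be the error field in (S3), evaluated on the graph. Then
$$
k_\tau+ak_x+h_{0,x}k=E_2-E_1h_{0,x}.
$$
The propagator and the length of the time interval are each $\lesssim\mu_0^{-1/2}$, so $|k|\lesssim\mu_0^4$. The equation for $k_x$ has zeroth-order coefficient $a_x+h_{0,x}$ and a source of size $\lesssim\mu_0^{7/2}$. Hence $|k_x|\lesssim\mu_0^2$, which closes the bootstrap.

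For $m\ge2$, using $\operatorname{div}V=0$, the expression
$$\big(\partial_\tau+a\partial_x+(m+1)a_x\big)\partial_x^mh$$
is a polynomial in derivatives of $V$ and lower derivatives of $h$. Induction and (4.1) bound all $x$-derivatives. The equation then bounds the time derivatives. ∎

Define the width $w(\tau,x)$, which is even in $x$, by
$$
w_\tau+(aw)_x=0,\qquad w(0,x)=w_0:=\exp\big(-(\log G_0)^{3/2}\big).
$$
The number $w_0$ is smaller than every fixed negative power of $G_0$, but $1/w_0=G^{o(1)}$.

Differentiate $(\partial_\tau+a\partial_x)\log w=-a_x$ and use (4.1). This shows that each derivative of $\log w$ is bounded by a power of $G_0$, and that $w\lesssim w_0\mu_0^{-1/2}$.

We have $a(\tau,0)=0$, $a_x(\tau,0)\ge1-2\sqrt{\mu_0}$, and $a_x\le1+2\mu_0$ everywhere. Therefore
$$w(\tau,0)\lesssim w_0e^{-\tau}\lesssim w(\tau,x).$$
So there is $\tau_*\in[2,\log G]$ with $w(\tau_*,0)=1/G$. From now on $0\le\tau\le\tau_*+1$. This range lies in the old active interval, and on it
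$$
G^{-1}\lesssim w\lesssim w_0\mu_0^{-1/2},\qquad \log w\ \text{is tame}. \tag{4.2}
$$

## 5. The filament

Let $\mathcal S=\{|x|\le1/\mu_0,\ |\zeta|\le y_1+2\}$. For a tame function $\tilde h(\tau,x)$ put
$$
\Phi(\tau,x,\zeta)=\big(x,\ \tilde h(\tau,x)+w(\tau,x)\zeta\big).
$$
For $F$ supported in the interior of $\mathcal S$, let $F^\sharp=F\circ\Phi^{-1}$, extended by zero. In this section $\mathcal O$ refers to $(\tau,x,\zeta)$ and to any additional parameters on which $\tilde h$ and $F$ depend.

In the old variables the velocity operator is $\mathcal V=\nabla^\perp\Gamma_M*$, where $\Gamma_M=\nu^{-1}\Gamma\circ M$.

### 5.1. The velocity of a thin filament

**Lemma 5.1.** *Suppose that $|p|^j|\nabla^j\mathcal G(p)|\le G^{o(1)}\mathcal G^*(p)$ for each $j\ge 0$, with $\mathcal G^*$ locally integrable. Then*
$$
\big|\partial^\gamma[(\mathcal G*F^\sharp)\circ\Phi]\big|\le G^{o(1)}\sum_{\gamma'\le\gamma}\big(\mathcal G^**|\partial^{\gamma'}F|^\sharp\big)\circ\Phi . \tag{5.1}
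$$
*Consequently:*

*(a) If $F$ is tame, then $(\mathcal VF^\sharp)\circ\Phi=\mathcal O(G^{(1-\beta)_+})$.*

*(b) If $GwF$ is tame, then $(\Gamma_M*F^\sharp)\circ\Phi=\mathcal O(G^{-\min\{1,\beta\}})$ and $(\mathcal VF^\sharp)\circ\Phi=\mathcal O(G^{1-\beta})$.*

*Proof.* Write the convolution as
$$
\iint\mathcal G(\Delta)\,F(x+x',\zeta+\zeta')\,w(x+x')\,dx'd\zeta',
$$
where
$$
\Delta=\Phi(x,\zeta)-\Phi(x+x',\zeta+\zeta')=-\Big(x',\ x'\!\int_0^1(\tilde h_x+\zeta w_x)(x+sx')\,ds+w(x+x')\zeta'\Big).
$$
The inner integral is tame, so $|x'|+w(x+x')|\zeta'|\le G^{o(1)}|\Delta|$. By (4.2), each derivative of $w$ is bounded by $G^{o(1)}w$. Hence each derivative of $\Delta$ at fixed $(x',\zeta')$ is bounded by $G^{o(1)}|\Delta|$. Differentiating under the integral gives (5.1).

For the velocity bounds, split $\Gamma_M$ smoothly at radius $1/G$. In the near part, put $\nabla^\perp$ on $F^\sharp$. In both cases $F$ is tame, so $(\nabla F^\sharp)\circ\Phi=\mathcal O(G)$. The near kernel has mass $G^{-\beta+o(1)}$, so this part is $\mathcal O(G^{1-\beta})$.

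In the far part, put $\nabla^\perp$ on the kernel. Up to factors $G^{o(1)}$, the bounds in cases (a) and (b) are, respectively,
$$
\int_{1/(2G)\le|p|\le G^{o(1)}}|p|^{\beta-3}dp\le G^{(1-\beta)_++o(1)},\qquad \frac1G\int\Big(|x'|+\frac1G\Big)^{\beta-3}dx'\lesssim G^{1-\beta}.
$$
Finally, the stream function in (b) and its derivatives are bounded by
$$
G^{-1+o(1)}\iint_{|x'|\le2/\mu_0,\ |\zeta'|\le C}\big(|x'|+|\zeta'|/G\big)^{\beta-2}dx'd\zeta'\le G^{-\min\{1,\beta\}+o(1)}.\qquad∎
$$

### 5.2. The equations in filament coordinates

We seek a filament of the form $Ag^\sharp$. Put $(W_1,W_2)=(V+A\mathcal Vg^\sharp)\circ\Phi$, and define
$$
W_3=-\frac1w\int_0^\zeta\big(w_\tau+(wW_1)_x\big)\,d\zeta,
$$
$$
R_1=(\tilde h_\tau+W_1\tilde h_x-W_2)\big|_{\zeta=0},\qquad R_2=g_\tau+W_1g_x+W_3g_\zeta .
$$
Particle trajectories satisfy
$$
\dot x=W_1,\qquad\dot\zeta=W_3-R_1/w. \tag{5.2}
$$
At $\zeta=0$ this is the chain rule. For other $\zeta$ it follows from incompressibility, which reads $w_\tau+(w\dot x)_x+(w\dot\zeta)_\zeta=0$. Thus
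$$
\big(\partial_\tau+(V+A\mathcal Vg^\sharp)\cdot\nabla\big)g^\sharp=(R_2-R_1g_\zeta/w)^\sharp. \tag{5.3}
$$

**The passive problem.** Let $v=(W_1,W_3)$ be computed with $\tilde h=h$ and $A=0$. Then $v-(a,0)$ is $w$ times a field whose derivatives are bounded by powers of $G_0$. In particular, $\|v-(a,0)\|_{C^1}\le\sqrt{w_0}$.

Backward trajectories of $v$ starting in $|\zeta|\le y_1+1$ stay in $\mathcal S$, and $\zeta$ changes by $o(1)$ along them. By (4.1), the backward propagator of $\operatorname{diag}(a_x,0)$ is $\lesssim\mu_0^{-1/2}$. By Gronwall's inequality, the backward propagator of $\nabla v$ differs from it by $o(1)$. Higher derivatives of the flow solve the same variational equation, with sources that are polynomial in lower derivatives. Hence *the backward flow of $v$ is tame*.

Since $a(\tau,0)=0$ and $a_x\ge\frac15$ on $[-1,1]$, the backward trajectory from $(\tau_*,0,\zeta)$ stays in $|x|\lesssim\sqrt{w_0}$. At $\tau=0$ its second coordinate is $\zeta_0(\zeta)$, where $\zeta_0$ is tame and $\zeta_0-\mathrm{id}=o(1)$ in $C^1$.

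For $F(\zeta)$ supported in $[-y_1,y_1]$, let $\mathcal EF$ be the solution of $(\partial_\tau+v\cdot\nabla)\mathcal EF=0$ with initial value $\chi(x)F(\zeta_0^{-1}(\zeta))$. Then $(\mathcal EF)(\tau_*,0,\cdot)=F$.

Set $g^0=\mathcal E\Theta$, and let $\Sigma$ be the space-time support of $\nabla g^0$. It is a union of trajectories, and
$$
\Sigma\subset\{|x|\le6\log G,\ |\zeta|\le y_1\},\qquad \Sigma\cap\{|\tau-\tau_*|+|x|\le10\varepsilon\}\subset\{\zeta\in\mathcal Y\}. \tag{5.4}
$$
The second inclusion uses the tameness of the backward flow.

If $F=\mathcal O(s)$ is supported in $\Sigma$, then the equation
$$(\partial_\tau+v\cdot\nabla)\hat g=F \tag{5.5}$$
has a solution $\hat g=\mathcal O(s)$, supported in $\Sigma$, with $\hat g(\tau_*,0,\cdot)=0$. To obtain it, take the Duhamel solution and subtract $\mathcal E$ applied to its trace on that line.

**Lemma 5.2.** *Let $\iota=G^{-\kappa/N}$. For every $j\ge1$ there are an odd $\tilde h=h+\mathcal O(\iota)$ and an even $g=g^0+\mathcal O(\iota)$ such that*
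$$
\operatorname{supp}(g-g^0)\subset\Sigma,\qquad g(\tau_*,0,\cdot)=\Theta,\qquad R_1,R_2=\mathcal O(\iota^j).
$$

*Proof.* By Lemma 5.1(a) and the choice of $A$,
$$(R_1,R_2)=\mathsf R_0(\tilde h,g)+\iota\,\mathsf R_1(\tilde h,g),$$
where $\mathsf R_0$ is the passive part. Both maps send tame families to tame families. Since $\mathsf R_0(h,g^0)=0$, the case $j=1$ holds.

Suppose the claim holds for $j$, and add a correction $(\hat h,\hat g)=\mathcal O(\iota^j)$. Apply Taylor's formula to the tame family
$$(h,g^0)+s_1\iota^{-1}(\tilde h-h,\,g-g^0)+s_2\iota^{-j}(\hat h,\hat g),\qquad 0\le s_1,s_2\le\iota.$$
It shows that the residual changes by
$$
\big(\hat h_\tau+(a\hat h)_x,\ \ \hat g_\tau+v\cdot\nabla\hat g+v'[\hat h]\cdot\nabla g^0\big)+\mathcal O(\iota^{j+1}).
$$
Here $v'[\hat h]=\mathcal O(\iota^j)$ is the linearization of the passive field with respect to the curve.

Solve $\hat h_\tau+(a\hat h)_x=-R_1$ with zero initial value. By (4.1) and differentiation, $\hat h=\mathcal O(\iota^j)$. Then solve (5.5) with source $-R_2-v'[\hat h]\cdot\nabla g^0$, which is supported in $\Sigma$. Both operations preserve parity, and the new residual is $\mathcal O(\iota^{j+1})$. ∎

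Fix $j$ with $\iota^j\le G^{-N-2}$, and define the background
$$\theta^b=\theta+\chi_0(\tau)Ag^\sharp.$$
We claim that
$$
\|\mathcal F(\theta^b)-\mathcal F(\theta)\|_{C^N_{t,p}}\le AG^{o(1)}. \tag{5.6}
$$
For $\tau\le1$ we have $w\gtrsim w_0$, so $g^\sharp$ is tame in Cartesian variables and (5.6) is immediate.

For $\tau\ge1$ there are two contributions. The first is $A$ times (5.3), and each Cartesian space-time derivative of it costs at most $G^{1+o(1)}$. The second is $A\mathcal Vg^\sharp\cdot\nabla\theta$. By (S2) and (5.4), the supports of $g^\sharp$ and $\nabla\theta$ are at distance at least $1$ in $(x,y)$. So this term is $\mathcal O(A)$ in Cartesian variables. This proves (5.6).

## 6. A slowly growing wave on the filament

### 6.1. Inner coordinates

By QR factorization, there are a rotation $O$ and numbers $r,c_1>0$ and $c_2$ such that
$$
M\big(x,\ \tilde h_x(\tau_*,0)x+\zeta/G\big)=rO\,(c_1Gx+c_2\zeta,\ \zeta).
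$$
The numbers $(Gr)^{\pm1}$, $c_1^{\pm1}$ and $c_2$ are tame. Put
$$
S=Ar^{\beta-2}/\nu=G^{2\kappa-\kappa/N+o(1)},\qquad \hat t=S(\tau-\tau_*),\qquad \hat p=(rO)^{-1}p .
$$
In the variables $(\hat t,\hat p)$, the scalar divided by $A$ again obeys (1.1), with the force divided by $A\nu S$. We use these units throughout this section. Up to tame constants, stream functions are $G^{\beta}$ times those in Lemma 5.1, and velocities are $G^{\beta-1}$ times those in Lemma 5.1.

We work in the time window
$$
T:=\lambda\hat t\in[T_-,1],\qquad T_-=-(\log G)^2 .
$$
Since $S\ge G^{\kappa-o(1)}$, we have $|\tau-\tau_*|\le\varepsilon^2$ there.

Let $\bar x(\tau,x)$ solve $\bar x_\tau+W_1(\tau,x,0)\bar x_x=0$ with $\bar x(\tau_*,x)=x$. On the part $|x|\le9\log G$ of the strip $\mathcal S$, define
$$
X=c_1G\bar x+c_2\zeta,\qquad Y=\zeta,\qquad z=X/L,\qquad L=c_1G\varepsilon .
$$
The *core* is the region $|z|\le3$.

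**For functions on the strip, $\mathcal O$ now refers to the variables $(T,z,Y)$.** In particular, an $X$-derivative gains a factor $1/L$.

Since $z=x/\varepsilon+\mathcal O(\varepsilon)$, the variables $(T,x/\varepsilon,\zeta)$ define the same classes. Functions that were tame in Section 5 remain tame. Lemma 5.1 also remains valid, because only indices $\gamma'\le\gamma$ occur in (5.1) and the rescaling multiplies each derivative by a factor at most $1$.

Write $\hat p=\Xi(\hat t,X,Y)$ and $J=\det D\Xi=Gw/\bar x_x$. By (4.2), $1/J=\mathcal O(1)$. Let $b$ be the particle velocity of $\theta^b$ in the coordinates $(\hat t,X,Y)$. By (5.2),
$$
b_1=S^{-1}\big[c_1G\bar x_x(W_1-W_1|_{\zeta=0})+c_2\dot\zeta\big]=\mathcal O(G/S),\qquad b_2=S^{-1}\dot\zeta=\mathcal O(1/S). \tag{6.1}
$$

**Lemma 6.1.** *In the core,*
$$
D\Xi=I+\mathcal O(\varepsilon),\qquad g=\Theta(Y)+\mathcal O(\varepsilon),\qquad b=(U(Y),0)+\mathcal O(\lambda^4).
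$$
*If $F=\mathcal O(1)$ vanishes for $|Y|\ge y_1$, then in the core*
$$
\big(\Gamma_d*(Fe^{i\xi X})^\sharp\big)\circ\Xi=e^{i\xi X}\big(K_\xi^dF+\mathcal O(\lambda^4)\big). \tag{6.2}
$$

*Proof.* For $|z|\le4$, a function that is tame in $(\tau,x,\zeta)$ differs by $\mathcal O(\varepsilon)$ from its value at $(\tau_*,0,\zeta)$. Apply this to $g$, $\tilde h_x$, $\bar x_x$ and $\log w$. It gives $Gw=1+\mathcal O(\varepsilon)$ and $w_x=\mathcal O(1/G)$. The first two claims follow, on the larger region $|z|\le4$.

Let $\mathbf X=(X,Y)$ be in the core. The left side of (6.2) equals
$$
e^{i\xi X}\int\Gamma_d\big(\Xi(\mathbf X+\mathbf X')-\Xi(\mathbf X)\big)\,e^{i\xi X'}(JF)(\mathbf X+\mathbf X')\,d\mathbf X'.
$$
On the support of the integrand, the two $x$-coordinates differ by at most $dG^{-1+o(1)}$, so the two values of $z$ differ by $o(1)$. The argument of $\Gamma_d$ is therefore $(I+\mathcal O(\varepsilon))\mathbf X'$, and $|\mathbf X'|\le2d$.

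Replace this argument by $\mathbf X'$, replace $J$ by $1$, and replace $z+X'/L$ by $z$. Since $d/L\le\varepsilon$, the integrand changes by $|\mathbf X'|^{\beta-2}\mathcal O(\varepsilon)$. The total error is $\mathcal O(\varepsilon d^2)$, which proves (6.2).

It remains to compute $b_1$. It is $\mathcal O(1/S)$ at $\zeta=0$. In the core, the contribution of $V$ to (6.1) is $\mathcal O(1/S)$, because $w=\mathcal O(1/G)$ there.

Let $\psi=(\Gamma*g^\sharp)\circ\Xi$. The self-induced field has components $J^{-1}(-\psi_Y,\psi_X)$. At fixed $x$ we have $\partial_\zeta=\partial_Y+c_2\partial_X$, and $J$ does not depend on $\zeta$. Therefore
$$
\partial_\zeta b_1=-J^{-1}\partial_\zeta^2\psi+\mathcal O(1/S).
$$
By (6.2) and (2.2), the kernel $\Gamma_d$ contributes $-U'+\mathcal O(\lambda^4)$ to $\partial_\zeta^2\psi$. For the remaining kernel, note that $\Xi$ is affine in $\zeta$ at fixed $x$, with tame slope in the core. Estimate (5.1), applied to $\nabla^2(\Gamma-\Gamma_d)$, shows that it contributes $\mathcal O(d^{\beta-2})$. Integrating in $\zeta$ completes the proof. ∎

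### 6.2. A class of perturbations

The wave generates a mean flow, which acts nonlocally on the whole filament and on the older layers. The perturbations we use must include these effects.

For $(m,l)\in\mathbb Z^2$ put $\xi_{m,l}=m-\sigma\lambda^2l$. An *array* $\omega$ has three kinds of components.

- **Oscillatory amplitudes** $\omega_{m,l}(T,z,Y)$, supported in $\{|z|\le1+o(1),\ Y\in\mathcal Y\}$. The indices range over a finite subset of $\mathbb Z^2\setminus\{0\}$ that does not depend on $G$. In particular, $|\xi_{m,l}|\gtrsim\lambda^2$.
- **A mean part** $\rho(T,z,Y)$, supported in
$$\{|z|\le7\varepsilon^{-1}\log G,\ |Y|\le y_1\}\setminus\{|z|<3,\ |Y|<y_0\}.$$
By (5.4), this set contains the support of $\nabla g$.
- **An exterior part** $\eta(T,x,y)$, which vanishes on $\Pi_0$ and where $|p|\ge2-1/G_0$. For $\eta$, the notation $\mathcal O$ refers to $(T,x,y)$.

The array represents the function
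$$
\Big(\sum\omega_{m,l}\,e^{i\xi_{m,l}X}+\rho/J\Big)^\sharp+\eta/G,
$$
which we also denote by $\omega$.

Amplitudes with odd $m$ are of *type I*. All other components are of *type II*. We write $\omega\in\mathcal A(s_1,s_2)$ if its type I components are $e^{T/2}\mathcal O(s_1)$ and its type II components are $e^{T/2}\mathcal O(s_2)$.

Adding $\omega$ to $\hat\theta=\theta^b/A$ changes the force by $\mathcal L\omega+\mathcal B(\omega,\omega)$, where
$$
\mathcal L\omega=\partial_{\hat t}\omega+\mathcal U\hat\theta\cdot\nabla\omega+\mathcal U\omega\cdot\nabla\hat\theta,\qquad \mathcal B(\omega,\omega')=\mathcal U\omega\cdot\nabla\omega'.
$$

For an oscillatory component $Fe^{i\xi X}$ with $F=\mathcal O(1)$, the far-field stream function
$$
\iint(\Gamma-\Gamma_d)(\hat p-\Xi)\,JF\,e^{i\xi X}\,dX\,dY
$$
is negligible in $(\hat t,\hat p)$ on the whole plane. Indeed, each integration by parts in $X$ gains a factor $G^{o(1)}/(|\xi|d)\le G^{o(1)}\lambda^2$. The same argument shows that $K_\xi^dF-K_\xi F$ is negligible.

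We therefore redefine $\mathcal L$ and $\mathcal B$ by using $\Gamma_d$ to compute the velocity of the oscillatory components. The negligible difference goes into the force.

**Lemma 6.2.** *The operators $\mathcal L$ and $\mathcal B$ map arrays to arrays. Define $\mathcal L_0$ by*
$$
(\mathcal L_0\omega)_{m,l}=(\lambda\partial_T+i\xi UP_\xi)\,\omega_{m,l},\qquad\xi=\xi_{m,l},
$$
*and by $\mathcal L_0=\lambda\partial_T$ on $\rho$ and $\eta$. Then*
$$
(\mathcal L-\mathcal L_0)\,\mathcal A(s_1,s_2)\subset\mathcal A(\lambda^4s_1,\lambda^4s_2),
$$
$$
\mathcal B\big(\mathcal A(s_1,s_2),\mathcal A(s_1',s_2')\big)\subset\mathcal A(s_1s_2'+s_2s_1',\ s_1s_1'+s_2s_2').
$$

*Proof.* Both $\mathcal L-\mathcal L_0$ and $\mathcal B$ act at fixed $T$, and $e^{T}\lesssim e^{T/2}$. So we may omit the weights and consider components of size $\mathcal O(1)$. On the strip, a stream function $\psi$ acts on a scalar $F$ as $J^{-1}\{\psi,F\}$, with the bracket taken in $(X,Y)$.

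*Oscillatory components.* By (6.2), the stream function of $Fe^{i\xi X}$ is $e^{i\xi X}(K_\xi F+\mathcal O(\lambda^4))$. On the strip it is supported in $|z|\le1+o(1)$, and it vanishes outside $\Pi_0$.

If $m\ne0$, then $K_\xi F=\mathcal O(1)$. If $m=0$, then $|\xi|\sim\lambda^2$ and
$$
K_\xi F=n_\xi\int F\,dY+\mathcal O(1),\qquad n_\xi=\frac1{2\pi}\int_{-1}^1(\xi^2+\vartheta^2)^{-\beta/2}d\vartheta=\mathcal O(\lambda^{4\kappa-2}). \tag{6.3}
$$
To see this, replace $e^{iY\vartheta}\hat F(\vartheta)$ by $\hat F(0)$ for $|\vartheta|\le1$ in the Fourier integral. The error is controlled by $\int_{-1}^1|\vartheta|^{1-\beta}d\vartheta$.

In both cases the $(X,Y)$-gradient of the stream function is $e^{i\xi X}\mathcal O(1)$. Lemma 6.1 now gives
$$
\mathcal L(Fe^{i\xi X})=e^{i\xi X}\big(\lambda F_T+i\xi UF+i\xi\Theta'K_\xi F+\mathcal O(\lambda^4)\big).
$$

*Non-oscillatory components, on the strip.* Let $\psi$ be the stream function of $(\rho/J)^\sharp+\eta/G$. Lemma 5.1(b) for $\rho$, and a direct estimate for $\eta$, give
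$$
\psi=\mathcal O(G^{1-2\kappa})\ \text{on the strip},\qquad \nabla_{X,Y}\psi=\mathcal O(1)\ \text{in the core}. \tag{6.4}
$$
Each term in a bracket contains one $X$-derivative. Hence, for every $F=\mathcal O(1)$,
$$
\{\psi,F\}=\mathcal O(G^{1-2\kappa}/L)=\mathcal O(\lambda^4). \tag{6.5}
$$
With $F=g$, this bounds the contribution of $\mathcal U\omega\cdot\nabla\hat\theta$ to the mean part. For the transport term, incompressibility and (6.1) give
$$
J(\partial_{\hat t}+b\cdot\nabla)(\rho/J)=\lambda\rho_T+\operatorname{div}(b\rho)=\lambda\rho_T+\mathcal O\big(1/(S\varepsilon)\big),
$$
and $1/(S\varepsilon)\le\lambda^4$.

*Non-oscillatory components, outside $\Pi_0$.* In the old spatial variables, the exterior part of $(\mathcal L-\mathcal L_0)\omega$ is
$$
S^{-1}\Big[(V+A\mathcal Vg^\sharp)\cdot\nabla\eta+\mathcal V\big(G(\rho/J)^\sharp+\eta\big)\cdot\nabla\theta\Big].
$$
The filament is at distance at least $1$ from this region, and $Gw/J=\mathcal O(1)$. So this expression is $\mathcal O(1/S)$. This completes the linear estimate.

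*Products.* A product involving an oscillatory component is supported in the core. There, the gradients of all stream functions and all components have amplitudes $\mathcal O(1)$. The indices $(m,l)$ add, and we assign terms of total index zero to the mean part.

Products of non-oscillatory components are bounded on the strip by (6.5) with $F=\rho'/J$. Outside $\Pi_0$ they are $\mathcal O(1/S)$, as above. All the support conditions are preserved. A product is of type I exactly when one of its two factors is of type I. ∎

### 6.3. An approximate inverse

Define classes of corrections and of residuals by
$$
\mathcal W(s)=\mathcal A(s,\lambda^\kappa s),\qquad\mathcal R(s)=\mathcal A(\lambda^2s,\lambda^{2-\kappa}s).
$$
Lemma 6.2 gives
$$
(\mathcal L-\mathcal L_0)\mathcal W(s)\subset\mathcal R(\lambda^2s),\qquad\mathcal B(\mathcal W(s),\mathcal W(s'))\subset\mathcal R(\lambda^{\kappa-2}ss'). \tag{6.6}
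$$
The factor $\lambda^{\kappa-2}$, rather than $\lambda^{-2}$, is what permits an amplitude $\delta\gg\lambda^2$.

**Lemma 6.3.** *For every $R\in\mathcal R(s)$ there is $\omega\in\mathcal W(s)$ with $\mathcal L_0\omega-R\in\mathcal R(\lambda^\kappa s)$.*

*Proof.* We treat each component separately. We may lose a factor $\lambda^{-2}$ on type I components and $\lambda^{2\kappa-2}$ on type II components. Let $\mathcal I=\lambda^{-1}\int_{T_-}^TdT'$. This operator preserves the weight $e^{T/2}$.

*Mean and exterior parts.* Take $\omega=\mathcal IR$. There is no remainder, and $\lambda^{-1}\le\lambda^{2\kappa-2}$.

*The case $|m|\ge2$.* Take $\omega=P_m^{-1}(R/(imU))$. There is no loss, and the remainder is smaller than $R$ by a factor $\lambda$.

*The case $m=0$, $l\ne0$.* By (6.3), $\mathcal L_0=\lambda\partial_T+\mathcal N+\mathcal O(\lambda^2)$, where
$$\mathcal NF=i\xi n_\xi\,\Theta'\int F\,dY.$$
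The operator $\mathcal N$ has size $\mathcal O(\lambda^{4\kappa})$, and $\mathcal N^2=0$ because $\int\Theta'=0$. Thus $\omega=\mathcal IR-\mathcal N\mathcal I^2R$ solves $(\lambda\partial_T+\mathcal N)\omega=R$. The loss is $\lambda^{-1}+\lambda^{4\kappa-2}\lesssim\lambda^{2\kappa-2}$. The remainder is smaller than $R$ by a factor $\lambda^{2\kappa}$.

*The case $m=1$.* We have
$$
(i\xi U)^{-1}\mathcal L_0=P_1+\frac{\lambda}{iU}\partial_T+\lambda^2\sigma l\,qK'+\mathcal O(\lambda^3).
$$
Take
$$
\omega=Z(T,z)\,\Theta_1+i\lambda Z_T\,\Theta_2+\lambda^2\tilde\omega. \tag{6.7}
$$
By Lemma 2.1, the terms of order $1$ and $\lambda$ vanish. At order $\lambda^2$ we require
$$
P_1\tilde\omega+Z_{TT}\,\Theta_2/U+\sigma lZ\,qK'\Theta_1=\frac{R}{i\lambda^2U}.
$$
Since $\sigma=I_1/I_2$, the solvability condition is
$$
Z_{TT}-lZ=\frac1{i\lambda^2I_1}\int\frac{\phi R}U\,dY. \tag{6.8}
$$
The right side is $e^{T/2}\mathcal O(s)$.

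If $l\le0$, solve (6.8) with zero Cauchy data at $T_-$. If $l\ge1$, integrate the right side over $[T_-,1]$ against $-(2\sqrt l)^{-1}e^{-\sqrt l|T-T'|}$, and note that $\sqrt l>\frac12$. In both cases $Z=e^{T/2}\mathcal O(s)$. Lemma 2.1(b) then gives $\tilde\omega=e^{T/2}\mathcal O(s)$. The remainder is $e^{T/2}\mathcal O(\lambda^3s)$.

The case $m=-1$ follows by complex conjugation. ∎

Complex conjugation and the reflection $p\mapsto-p$ act on arrays and commute with $\mathcal L_0$, $\mathcal L$ and $\mathcal B$. By averaging, we may take all arrays below to be real and even.

### 6.4. Construction of the wave

For $l=j^2$, the function $Z=\chi(z)e^{jT}$ solves (6.8) with $R=0$. Use these solutions in (6.7), and take the real part of a linear combination. We obtain $\omega^0\in\mathcal A(\delta,0)$ with $\mathcal L_0\omega^0\in\mathcal R(\lambda\delta)$ and
$$
\omega^0=-\delta\,\chi(z)\,\Theta_1(Y)\sum_{j=1}^{12}\alpha_je^{jT}\cos(\xi_{1,j^2}X)\quad\text{modulo }\mathcal A(\lambda\delta,0). \tag{6.9}
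$$
By (6.6) and (3.1), the residual $\mathcal L\omega^0+\mathcal B(\omega^0,\omega^0)$ lies in $\mathcal R(\mu^6\delta)$.

Suppose that $\omega\in\mathcal W(\delta)$ has residual $R\in\mathcal R(s)$, with $s\le\delta$. Add the correction that Lemma 6.3 gives for $-R$. By (6.6) and (3.1), the new residual lies in
$$
\mathcal R\big((\lambda^\kappa+\lambda^2+\lambda^{\kappa-2}\delta)s\big)\subset\mathcal R(\mu^6s).
$$
After a number of steps depending only on $N$ and $\beta$, we have
$$
\omega-\omega^0\in\mathcal W(\mu^6\delta),\qquad\mathcal L\omega+\mathcal B(\omega,\omega)\in\mathcal R(G^{-N-3}). \tag{6.10}
$$

For $T\le1$ define
$$
\theta^+=\theta^b+A\chi_0(T-T_-)\,\omega .
$$
The cutoff produces a negligible error, since $e^{T/2}\lesssim G^{-(\log G)/2}$ where it varies.

Each physical space-time derivative of a function represented by an array costs at most $G^{1+o(1)}$. Returning to physical units multiplies the force by $A\nu S\le G^{1+o(1)}$. So (5.6) and (6.10) give
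$$
\|\mathcal F(\theta^+)-\mathcal F(\theta)\|_{C^N}\le AG^{o(1)},\qquad\|\theta^+-\theta\|_{C^m}\le AG^{m+o(1)}\quad(m\ge0). \tag{6.11}
$$

## 7. The new state and the first state

### The new pendulum flow

Consider the region
$$|T|\le1,\qquad |X|\le2/\mu,\qquad |Y|\le y_0/2,$$
and let $\mathcal O$ now refer to $(T,X,Y)$. By the support conditions, $\theta^+$ is spatially constant in this region.

By symmetry $\Xi(\hat t,0,0)=0$, so Lemma 6.1 gives $\Xi-\mathrm{id}=\mathcal O(\varepsilon/\mu)=\mathcal O(\lambda^4)$. The Cartesian velocity of the background is therefore
$$\partial_{\hat t}\Xi+D\Xi\,b=(U,0)+\mathcal O(\lambda^4).$$

By (6.2)–(6.4), (6.9) and (6.10), everything in $\omega$ except the displayed term of (6.9) contributes $\mathcal O(\mu^6\delta)$ to the velocity. In the displayed term we have $\chi(z)=1$, $K_\xi\Theta_1=\phi+\mathcal O(\lambda^2)$ and $\xi_{1,j^2}X=X+\mathcal O(\lambda)$. Its stream function is thus
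$$-\delta Z_*(T)\phi(Y)\cos X+\mathcal O(\lambda\delta).$$
The total velocity in inner units is
$$
\hat u=\big(U(Y)+\mathcal O(\delta),\ \ \delta Z_*(T)\phi(Y)\sin X+\mathcal O(\mu^6\delta)\big). \tag{7.1}
$$
Since $\lambda^4\le\mu^6\delta$, the same formula holds when $(X,Y)$ is read as the Cartesian point $\hat p$.

Define
$$
t_0'=t_0+\tau_*/\nu,\qquad\nu'=\nu S\sqrt\delta,\qquad M'=rO\operatorname{diag}(1,\sqrt\delta).
$$
These satisfy the size conditions for a state of level $G$. In the new normalized variables $(\tau',x',y')$ we have $\hat p=(x',\sqrt\delta\,y')$ and $T=\mu\tau'$. The new active interval is $0\le T\le\mu^{1/2}$.

Use $U'(0)=\phi(0)=1$, (2.3) and (3.1) in (7.1). On $\Pi_G$, during the new active interval, we obtain
$$
V'=\Big(\frac{\hat u_1}{\sqrt\delta},\frac{\hat u_2}\delta\Big)=\big(y',\ (1+\mu\tau')^{-2}\sin x'\big)+E',\qquad\|E'\|_{C^1}\le G^{o(1)}\mu^6\le\tfrac12\mu^5 .
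$$
Thus $\theta^+$ satisfies (S2) and (S3) with room to spare.

The values of $\theta^+$ at $(X,Y)=(0,0)$ and at $(X,Y)=(0,y_1+1)$ differ by $A\Theta(0)$. The physical distance between these two points is $G^{-1+o(1)}$.

### Completion of the proof of Proposition 3.1

It remains to obtain (S1), whose constants must not depend on the step. Let $B=2N+10$, let $\varrho_G$ be the mollifier $\varrho$ at scale $G^{-B}$, and set
$$
\theta'=\theta+\varrho_G*(\theta^+-\theta).
$$
The convolution uses only earlier times. So $\theta'$ is defined up to the end of the new active interval, and $\theta'=\theta$ for $t\le t_0$. It is even and vanishes for $|p|\ge2-1/G$.

Since $\|\theta^+-\theta\|_{L^\infty}\le1$, we have for every $\gamma$
$$
|\partial^\gamma\theta'|\le C_\gamma^*\big(G_0^{B_0(|\gamma|+1)}+G^{B|\gamma|}\big)\le C^*_\gamma G^{B(|\gamma|+1)},
$$
as soon as $G\ge2G_0^{B_0}$. This is (S1).

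By (6.11), $\|\theta'-\theta^+\|_{C^m}\le G^{m+1-B+o(1)}$. Hence mollification changes the force by at most $G^{-2}$ in $C^N$. It also changes $V'$ by at most $G^{-2}$ in $C^1$, and $\theta^+$ by at most $G^{-2}$ in $L^\infty$. So (S3) and (iii) hold.

Property (S2) persists because $\theta^+$ is spatially constant on a space-time neighborhood of the new box that is much wider than $G^{-B}$.

Property (ii) follows from (6.11), since $AG^{o(1)}$ is smaller than every fixed negative power of $G_0$. Finally, the new active interval has physical length at most $\varepsilon^2/\nu\le1/G_0$, which gives (i). ∎

### The first state

For large $G$ put $(X,Y)=Gp$ and $T=\lambda(t-2)$. For $T\le 1$ let
$$
\theta^+=\chi_0(t-1)\,G^{\beta-2}\chi(p_1)\big[\Theta(Y)-\delta Z_*(T)\Theta_1(Y)\cos X\big].
$$
Take $t_0=2$, $\nu=\sqrt\delta$ and $M=G^{-1}\operatorname{diag}(1,\sqrt\delta)$. No smallness of the force is needed at this stage.

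We compute the velocity in the variables $(X,Y)$, for $t\ge2$, $|X|\le2/\mu$ and $|Y|\le y_0/2$. Split $\Gamma=\Gamma_d+(\Gamma-\Gamma_d)$.

For the term containing $\Theta$, the near kernel gives $(U,0)+\mathcal O(\lambda^4)$, by (2.2). The far velocity vanishes at the origin by symmetry, and its derivatives are $\lesssim d^{\beta-2}$. It is therefore $\mathcal O(\lambda^4/\mu)=\mathcal O(\mu^6\delta)$.

For the oscillatory term, integration by parts in $X$ shows that the stream function is $-\delta Z_*(T)\phi(Y)\cos X$, up to a negligible error.

So (7.1) holds, and (S2) and (S3) follow as before. Mollifying at scale $G^{-12}$ gives a $(G,12)$-state. This completes the proof of Theorem 1. ∎

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing* and *Blowup for the Euler equations with smooth forcing*, manuscripts (2026).

[ABC] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.

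[CC] A. Castro, D. Córdoba, *Infinite energy solutions of the surface quasi-geostrophic equation*, Adv. Math. 225 (2010).

[CCCGW] D. Chae, P. Constantin, D. Córdoba, F. Gancedo, J. Wu, *Generalized surface quasi-geostrophic equations with singular velocities*, Comm. Pure Appl. Math. 65 (2012).

[CDLM] D. Córdoba, Ó. Domínguez, J. Lucas-Manchón, L. Martínez-Zoroa, *Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime*, arXiv:2608.17192.

[CM] D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, preprint (2024).

[CMT] P. Constantin, A. Majda, E. Tabak, *Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar*, Nonlinearity 7 (1994).

[Co] D. Córdoba, *Nonexistence of simple hyperbolic blow-up for the quasi-geostrophic equation*, Ann. of Math. 148 (1998).

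[Gr] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[HK] S. He, A. Kiselev, *Small scale creation for solutions of the SQG equation*, Duke Math. J. 170 (2021).

[HKK] H. Holden, K. H. Karlsen, T. Karper, *Operator splitting for two-dimensional incompressible fluid equations*, Math. Comp. 82 (2013).

[HPGS] I. Held, R. Pierrehumbert, S. Garner, K. Swanson, *Surface quasi-geostrophic dynamics*, J. Fluid Mech. 282 (1995).

[JZ] J. Jeon, A. Zlatoš, *Well-posedness and finite time singularity for touching g-SQG patches on the plane*, arXiv:2509.01687.

[KRYZ] A. Kiselev, L. Ryzhik, Y. Yao, A. Zlatoš, *Finite time singularity for the modified SQG patch equation*, Ann. of Math. 184 (2016).

[OAI] OpenAI, *Finite time blowup for the Euler equation* and *Finite time blowup for Navier–Stokes*, manuscripts (2026).

[SD] R. K. Scott, D. G. Dritschel, *Numerical simulation of a self-similar cascade of filament instabilities in the surface quasigeostrophic system*, Phys. Rev. Lett. 112 (2014), 144505.

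[Zh] F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.

[Zl] A. Zlatoš, *Local regularity and finite time singularity for the generalized SQG equation on the half-plane*, arXiv:2305.02427.
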